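\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tN}{\widetilde{N}}
\newcommand{\ta}{\widetilde{\alpha}}
\newcommand{\tu}{\widetilde{u}}
\newcommand{\bg}{\overline{g}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Bic}{\mathrm{B}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\inpr}[2]{\langle #1,#2\rangle}

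\begin{document}

\title{Bicentralizers of Actions of Amenable Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the bicentralizer conjecture of Houdayer and Marrakchi: an action
of an amenable locally compact group on an arbitrary II$_1$ factor is
strictly outer if and only if it is faithful and has trivial bicentralizer.
More generally, we compute the bicentralizer of a state preserving action on
a von Neumann algebra of any type in terms of its canonical extension.
The proof rests on a Dixmier type averaging theorem for crossed products,
valid for every locally compact group.
\end{abstract}

\maketitle

\section{Introduction}
The bicentralizer of a faithful normal state consists of the elements that
asymptotically commute with all bounded sequences that are asymptotically
invariant under the modular group. A. Connes conjectured that it is trivial
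for every type III$_1$ factor. U. Haagerup \cite{Ha} showed that this is
equivalent to a Dixmier type averaging property, and so proved it for
injective factors. The version for inclusions was developed in \cite{AHHM}
and by A. Marrakchi \cite{M2}. Connes' conjecture was recently settled by
C. Houdayer and Marrakchi \cite{HM}. S. Zhou \cite{Z} gave another proof
using Poisson boundaries, and the relative conjecture is proved in \cite{O}.

In \cite{HM}, Houdayer and Marrakchi also define the bicentralizer
$\Bic(M,\alpha)$ of an action $\alpha$ of a locally compact group $G$ on a
II$_1$ factor $M$, with $\alpha$ in the role of the modular group.
Their \emph{bicentralizer conjecture for actions of amenable groups} says
that, for amenable $G$ and arbitrary $M$, the action is strictly outer,
$M'\cap(M\rtimes_\alpha G)=\C$, if and only if it is faithful and
$\Bic(M,\alpha)=\C$. For discrete groups this follows from work of S. Popa,
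D. Shlyakhtenko and S. Vaes \cite{PSV}. The cases of groups with a compact
open subgroup and of $G=\R$ are proved in \cite{HM}, where the latter is the
key to the classification of flows on the hyperfinite II$_1$ factor.
The argument for $\R$ exploits a special arithmetic property of this group.
To our knowledge, the conjecture was open already for $\R^2$.

The purpose of this paper is to prove the conjecture for all amenable groups
(Corollary 4.4), under the usual separability assumptions. In fact, we
compute the bicentralizer with no outerness assumption, for inclusions, and
for algebras of any type (Theorem 4.3). As an application, every cocycle of a
strictly outer action of an amenable group on a II$_1$ factor is a limit of
coboundaries (Corollary 4.6); in \cite{HM} such a result is obtained for
abelian groups.

For algebras of arbitrary type we use the core, as does M. Izumi's paper \cite{I1}.
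Building on work of Haagerup and E. St{\o}rmer \cite{HS}, Izumi carries
endomorphisms and group actions to the core by the canonical extension, and
singles out what becomes inner there. This modular part is recorded by a
relative commutant in a crossed product of the core, and it is read off from
Fourier coefficients \cite[Theorem 5.5]{I1}. Our answer has a
similar form: for an action $\alpha$ preserving a state, the
bicentralizer is spanned by the Fourier coefficients of
$M'\cap(\tM\rtimes_{\ta}G)$. The canonical extension also enters the proof. Our main argument
needs states with large centralizers, and the core has them.
The price is that $G$ becomes $G\times\R$, which does no harm because the
argument works for all groups.

The main step is an averaging theorem (Theorem 3.6). For every action of
every locally compact group, some conditional expectation from
$M\rtimes G$ onto $M'\cap(M\rtimes G)$ is a limit of maps
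$x\mapsto\sum a_i^*xa_i$ with $a_i\in M$. The natural attempt is to run a
random walk on the unitary group of $M$. Among its first $n$ steps there is
one at which the relevant commutators have square norm $O(1/n)$.
However, to exploit that step one has to resolve the oscillation in $G$ of
the preceding part of the walk, and this costs a factor that grows with
$n$ to a power depending on the dimension of $G$. Our new ingredient is a
square root operation that resets the oscillation while keeping the steps
already made (Lemma 2.3). Nesting it $L$ times gives a process with $b^L$
steps whose oscillation is only $O(b)$, and this beats any dimension.

Several tools are borrowed. The square root operation is a form of the dual
map of L. Accardi--C. Cecchini \cite{AC} and D. Petz \cite{P}.
Lemma 3.3 is a version of the entropy method for random walks \cite{KV}.
Random walks on von Neumann algebras and their boundaries are studied in
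\cite{I2} and \cite{DP}, and are applied to the Dixmier property in \cite{Z}.
The plan of deducing a statement on bicentralizers from an averaging
property is that of \cite{Ha} and \cite{M2}, and Lemma 4.2 is an elementary
variant of the ultrapower implementation of binormal states in \cite{M2}.
None of the earlier bicentralizer theorems is used in our proofs.

\section{Balanced Columns}
We begin with notation. General references are \cite{T} for modular theory,
\cite{NT} for crossed products, and \cite{OP} for relative entropy.
Von Neumann algebras other than ultrapowers have separable preduals,
groups are locally compact and second countable, and actions are continuous.
We use a left Haar measure on $G$, and write $l$ for the left regular
representation. For an action $\alpha$ of $G$ on $N$, we define
$\pi_\alpha:N\to N\otimes L^\infty(G)$ by
$$\pi_\alpha(x)(s)=\alpha_s(x).$$
We realize $N\rtimes_\alpha G$ as the algebra generated by $\pi_\alpha(N)$
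and the right regular representation. It is the fixed point algebra of
$N\otimes B(L^2(G))$ under $\alpha\otimes\Ad\, l$. For $f\in L^2(G)$,
$\omega_f$ is the vector functional of $f$.

We regard the standard Hilbert space $L^2(N)$ as an $N$-$N$ bimodule.
The vector of $\psi\in N_*^+$ in the positive cone is $\psi^{1/2}$, the
canonical implementation of $\alpha_g$ is $U_g$, and
$g\psi=\psi\circ\alpha_g^{-1}$. For Hilbert spaces $X$ and $Y$, we view
$L^2(N)\otimes X\otimes\overline{Y}$ as a corner of the standard space of
$N\otimes B(X\oplus Y)$. Thus its vectors can be multiplied on both sides by
matrices over $N$, and have polar decompositions $\eta=w|\eta|$.
We let $U_g$ act on the first tensor factor. We shall use the
Powers--St{\o}rmer inequality and the Araki--Yamagami inequality \cite{AY}:
\begin{equation}\label{PS}
\|\psi^{1/2}-\psi'^{1/2}\|^2\leq\|\psi-\psi'\|,\qquad
\big\||\eta|-|\eta'|\big\|\leq\sqrt{2}\,\|\eta-\eta'\|.
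\end{equation}
If $E:M\to N$ is a faithful normal conditional expectation, we regard
$L^2(N)$ as an $N$-$N$ subbimodule of $L^2(M)$, identifying $\psi^{1/2}$ with
$(\psi\circ E)^{1/2}$.

\begin{definition}
A \textit{column} in $N$ is a finite family $a=(a_i)_{i\in I}$ in $N$ with
$\sum_i a_i^*a_i=1$. For an inclusion $N\subset\cB$, let $\cD(N\subset\cB)$
be the point-weak$*$ closure of the set of maps $x\mapsto\sum_ia_i^*xa_i$ on
$\cB$, where $a$ runs over the columns in $N$. We say that $N\subset\cB$ has
the \textit{averaging property} if some member of $\cD(N\subset\cB)$ has its
range in $N'\cap\cB$.
\end{definition}

Such a member is a conditional expectation, not necessarily normal.
The maps given by columns form a convex set, and $\cD(N\subset\cB)$ is
compact and closed under composition. It also contains the maps given by
infinite sequences with $\sum_ia_i^*a_i=1$, as one sees by replacing a tail
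with the single element $(\sum_{i>n}a_i^*a_i)^{1/2}$.
The averaging property is the weak Dixmier property of \cite{M1} with
columns in place of convex combinations of unitaries
(cf.\ \cite[Section 4]{Z}).

For the rest of this section we fix an action $\alpha$ of $G$ on $N$ and a
faithful normal state $\varphi$, which need not be invariant.
We put $\xi=\varphi^{1/2}$. The product of two columns is the column
$aa'=(a_ia'_j)_{i,j}$. We write $a\xi$ for the unit vector
$(a_i\xi)_i\in L^2(N)\otimes\C^I$.

\begin{definition}
A column $a$ is \textit{balanced} if $\varphi(\sum_ia_i^*xa_i)=\varphi(x)$
for all $x\in N$. The \textit{oscillation} of a finite family $a$ at
$h\in G$ is
$$\mu_h(a)=\|(\alpha_h(a)-a)\xi\|.$$
\end{definition}

If $a$ and $a'$ are balanced, so is $aa'$, and
\begin{equation}\label{sub}
\mu_h(aa')\leq\|\alpha_h(a)(\alpha_h(a')-a')\xi\|+\|(\alpha_h(a)-a)a'\xi\|
=\mu_h(a')+\mu_h(a).
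\end{equation}
The point of the next lemma is that the bound in (2) does not depend on $a$.
We regard $f\in L^2(G)$ as the element $1\otimes f$ of
$N\otimes B(\C,L^2(G))$.

\begin{lemma}
Let $a=(a_j)_{j\in I}$ be a column in $N$ and $f\in L^2(G)$ be a unit vector.
Then there is a balanced column $a^\sharp$, indexed by $I\times I$, with the
following properties:
\begin{itemize}
\item[$(1)$] There is a countable family $(w_i)_{i\in I'}$ in
$N\otimes B(\C,L^2(G))$, with $I\subset I'$ and $\sum_iw_iw_i^*=1$, such that
$w_i^*\pi_\alpha(a_j)f$ equals $a^\sharp_{ij}$ for $i\in I$ and vanishes for
$i\notin I$.
\item[$(2)$] $\mu_h(a^\sharp)\leq 3\|l(h)f-f\|+3\|U_h\xi-\xi\|$ for all
$h\in G$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\eta_j=\pi_\alpha(a_j)f\xi$, that is,
$\eta_j(g)=f(g)\alpha_g(a_j)\xi$. Let $\eta=w|\eta|$ be the polar
decomposition of the row $\eta=(\eta_j)_{j\in I}$. Here
$|\eta|\in L^2(N\otimes B(\C^I))$, and $w$ is a row $(w_i)_{i\in I}$ of
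elements of $N\otimes B(\C,L^2(G))$. We set
$a^\sharp_{ij}=w_i^*\pi_\alpha(a_j)f$, so that
$a^\sharp_{ij}\xi=|\eta|_{ij}$.

Since $ww^*\eta_j=\eta_j$ and $\xi$ is separating, we have
$ww^*\pi_\alpha(a_j)f=\pi_\alpha(a_j)f$. Hence $a^\sharp$ is a column.
We obtain (1) by adding to the $w_i$ the elements $(1-ww^*)e_n$, where
$(e_n)$ is an orthonormal basis of $L^2(G)$. As $|\eta|$ is self-adjoint,
for $x\in N$ we have
$$\sum_{i,j}\|x|\eta|_{ij}\|^2=\sum_{i,j}\||\eta|_{ji}x^*\|^2
=\sum_{i,j}\|a^\sharp_{ji}\xi x^*\|^2=\|\xi x^*\|^2=\|x\xi\|^2,$$
so $a^\sharp$ is balanced.

The row $\eta'=(U_h\otimes l(h))\eta$ satisfies $|\eta'|=U_h|\eta|$ and
$$\eta'_j(g)=f(h^{-1}g)\alpha_g(a_j)U_h\xi.$$
Thus $\|\eta'-\eta\|\leq\|l(h)f-f\|+\|U_h\xi-\xi\|$. On the other hand,
$U_h|\eta|=\alpha_h(a^\sharp)U_h\xi$ gives
$\mu_h(a^\sharp)\leq\|U_h|\eta|-|\eta|\|+\|U_h\xi-\xi\|$.
Now (2) follows from \eqref{PS}.
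\end{proof}

\section{Averaging in Crossed Products}
In this section, $N\subset M$ is an inclusion with a faithful normal
conditional expectation, and $\alpha$ is an action of an arbitrary group $G$
on $N$. We do not require that $\alpha$ extend to $M$. We put
$$\cB=M\otimes B(L^2(G)),\qquad \pi=\pi_\alpha,\qquad
\cD=\cD(\pi(N)\subset\cB).$$
Our goal is to show that $\pi(N)\subset\cB$ has the averaging property.
We first treat finitely many unitaries of the following kind.

\begin{definition}
Let $G_1\subset G$ be an open subgroup with a compact normal subgroup $C$
such that $G_1/C$ is a connected Lie group. For $g\in G_1$, let $|g|$ be the
distance of $gC$ from the identity in a left invariant Riemannian metric.
Let $\varphi$ be a faithful normal state on $N$, $\xi=\varphi^{1/2}$, and
let $\{u_1=1,u_2,\dots,u_m\}$ be a self-adjoint set of unitaries in the
centralizer of $\varphi$. We call these data a \textit{Lipschitz system} if
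there is $\Lambda\geq1$ such that
\begin{itemize}
\item[(i)] $g\varphi\leq\Lambda\varphi$ for $g\in G_1$ with $|g|\leq1$;
\item[(ii)] $\|U_g\xi-\xi\|\leq\Lambda|g|$ and
$\|(\alpha_g(u_i)-u_i)\xi\|\leq\Lambda|g|$ for all $g\in G_1$ and all $i$.
\end{itemize}
\end{definition}

The basic example consists of an invariant tracial state and smooth
unitaries. The existence of enough Lipschitz systems in the semifinite case
is shown in the appendix.

\subsection{A hierarchy of columns}
We fix a Lipschitz system, and put
$$d=\dim G_1/C,\qquad L=2d+1.$$
The construction has two parameters, a number $0<\delta\leq1/L$ and an
integer $b\geq2$. In the end we let first $b\to\infty$ and then $\delta\to0$.
The letter $c$ denotes constants independent of $\delta$ and $b$, and
$c_\delta$ denotes constants independent of $b$. Both are independent of the
index $k$ introduced below.

We need two elementary facts about Lie groups. First,
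$|g^{-1}hg|\leq c|h|$ whenever $|g|\leq1$. Second, call a Borel set
$S\subset G$ with a base point $s\in S$ a \textit{cell} if
$S\subset s\{h\in G_1;\;|h|\leq b^{-2}\}$. Then a fixed compact subset of $G$
can be partitioned into at most $cb^{2d}$ cells.

Let $V=\{g\in G_1;\;|g|\leq\delta\}$. We choose a unit vector $f\in L^2(G)$
that is supported in $V$ and comes from a smooth function on $G_1/C$.
Applying Lemma 2.3 with this $f$, we define balanced columns by
$$a^{(0)}=(m^{-1/2}u_i)_{i=1}^m,\qquad
a^{(r+1)}=\big((a^{(r)})^b\big)^\sharp.$$
By (ii) and Lemma 2.3, (2),
\begin{equation}\label{osc}
\mu_h(a^{(r)})\leq c_\delta|h|,\qquad h\in G_1,\ r\geq0.
\end{equation}
For $g=(g_1,\dots,g_L)\in G^L$ we write $\bg_j=g_1\cdots g_j$. If $g\in V^L$,
then $|\bg_j|\leq L\delta\leq1$. For $k\in\{0,\dots,b\}^L$ we consider the
column
$$A_k(g)=\alpha_{\bg_L}\big((a^{(0)})^{k_L}\big)\cdots
\alpha_{\bg_2}\big((a^{(L-2)})^{k_2}\big)\,
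\alpha_{\bg_1}\big((a^{(L-1)})^{k_1}\big),$$
whose index set we call $I_k$. Put $X=L^2(G^L)$ and
$F(g)=f(g_1)\cdots f(g_L)$. We define a unit vector
$\Psi_k\in L^2(N)\otimes X\otimes\C^{I_k}$ and unitaries
$\tu_i\in N\otimes L^\infty(G^L)$ by
$$\Psi_k(g)=F(g)A_k(g)\xi,\qquad \tu_i(g)=\alpha_{\bg_L}(u_i).$$
Let $\nu_k$ be the state of $N\otimes B(X)$ given by $\Psi_k$, and let
$\varphi_{k,g}$ be the state of $N$ given by $A_k(g)\xi$.

\begin{lemma}
For $g,g'\in V^L$ and $h\in G_1$, the following hold:
\begin{itemize}
\item[$(1)$] $\Lambda^{-2L}\varphi\leq\varphi_{k,g}\leq\Lambda^{2L}\varphi$
and $\|\varphi_{k,g}-\varphi\|\leq c\delta$.
\item[$(2)$] $\|A_k(g')\xi-A_k(g)\xi\|\leq c_\delta\, b\max_j|g_j^{-1}g_j'|$.
\item[$(3)$] $\|U_h\Psi_k-\Psi_k\|\leq c_\delta\, b|h|$.
\end{itemize}
\end{lemma}

\begin{proof}
(1). A column $a$ acts on $N_*$ by the positive contraction
$\psi\mapsto\psi(\sum_ia_i^*\,\cdot\,a_i)$. The $j$th factor of $A_k(g)$,
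counted from the right, fixes $\bg_j\varphi$. By (i) and (ii), we have
$\Lambda^{-1}\varphi\leq\bg_j\varphi\leq\Lambda\varphi$ and
$\|\bg_j\varphi-\varphi\|\leq2\Lambda L\delta$. Hence each factor worsens the
comparison with $\varphi$ by at most a factor $\Lambda^2$, and increases the
distance from $\varphi$ by at most $4\Lambda L\delta$. This proves (1),
and also the same bounds for the partial products.

(2), (3). Suppose that each $\bg_j$ in the definition of $A_k(g)$ is replaced
with $\bg_jh_j$, where $h_j\in G_1$. We change the factors one at a time,
starting from the left. When the $j$th factor is changed, the factors on its
left form an isometry, and those on its right produce a state dominated by
$\Lambda^{2L+1}\bg_j\varphi$. By \eqref{sub} and \eqref{osc}, the vector
$A_k(g)\xi$ moves by at most
$$\Lambda^{L+1}\sum_{j=1}^Lk_j\,\mu_{h_j}(a^{(L-j)})
\leq c_\delta\, b\max_j|h_j|.$$
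For (2), take $h_j=\bg_j^{-1}\overline{g'}_j$. This is the product of the
conjugates of $g_i^{-1}g_i'$ by $g_{i+1}\cdots g_j$ for $i\leq j$.
For (3), take $h_j=\bg_j^{-1}h\bg_j$, and use (ii) together with
$U_h(A_k(g)\xi)=\alpha_h(A_k(g))U_h\xi$.
\end{proof}

\subsection{Entropy and variance}
Put $\Omega=\{0,\dots,b-1\}^L$. We show that most $k\in\Omega$ have two good
properties.

For the first we use the relative entropy $S(\psi|\sigma)$ of a normal state
$\psi$ with respect to a positive normal functional $\sigma$
\cite[Chapter 5]{OP}. It satisfies $S(\psi|\sigma)\geq-\log\sigma(1)$, and
$S(\psi|\sigma)\leq\log\lambda$ if $\psi\leq\lambda\sigma$.
If $\psi$ is the mean of states $\psi_1,\dots,\psi_m$, then Donald's identity
and Pinsker's inequality give
\begin{equation}\label{Donald}
\frac1m\sum_iS(\psi_i|\sigma)=S(\psi|\sigma)+\frac1m\sum_iS(\psi_i|\psi)
\geq S(\psi|\sigma)+\frac1{2m}\sum_i\|\psi_i-\psi\|^2.
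\end{equation}

\begin{lemma}
For at least half of the indices $k\in\Omega$, we have
$$\|\tu_i\nu_k^{1/2}-\nu_k^{1/2}\tu_i\|\leq
c_\delta\Big(\frac{\log b}{b}\Big)^{1/4},\qquad i=1,\dots,m.$$
\end{lemma}

\begin{proof}
We fix $k_1,\dots,k_{L-1}$ and use $j=k_L\in\{0,\dots,b\}$ as the index.
By definition,
\begin{equation}\label{rec}
\Psi_{j+1}=(m^{-1/2}\tu_i\Psi_j)_{i=1}^m.
\end{equation}
Partition $V^L$ into at most $c_\delta b^{2dL}$ products of cells, and let
$g^0$ be the base point of the piece containing $g$. Define
$$\Psi^0_j(g)=F(g)A_j(g^0)\xi,\qquad \tu_i^0(g)=\tu_i(g^0).$$
These satisfy \eqref{rec} as well. Lemma 3.2, (2), applied to $j$ and $j+1$,
gives
\begin{equation}\label{disc}
\|\Psi_j-\Psi_j^0\|\leq c_\delta/b,\qquad
\|\tu_i\Psi_j-\tu_i^0\Psi_j^0\|\leq c_\delta/b,\qquad 0\leq j<b.
\end{equation}

The nonzero restrictions of $F$ to the pieces form an orthogonal basis of a
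subspace $X^0\subset X$ of dimension $D\leq c_\delta b^{2dL}$.
The vector $\Psi_j^0$ defines a state $\nu_j^0$ of $N\otimes B(X^0)$, and
$\tu_i^0$ is a diagonal unitary in this algebra. By \eqref{rec},
$$\nu^0_{j+1}=\frac1m\sum_i\tu_i^0\nu_j^0\tu_i^{0*}.$$
Let $\sigma$ be the functional on $N\otimes B(X^0)$ that applies
$\bg_L\varphi$ to the diagonal entry of the piece with base point $g$, and
adds the results. Then $\sigma(1)=D$. Since $u_i$ is in the centralizer of
$\varphi$, $\sigma$ is invariant under $\Ad\,\tu_i^0$.
A positive $D\times D$ matrix over $N$ is dominated by $D$ times its diagonal
part, so Lemma 3.2, (1) gives $\nu_0^0\leq D\Lambda^{2L+1}\sigma$.
Summing \eqref{Donald} over $j$, we get
$$\frac1{2m}\sum_{j=0}^{b-1}\sum_i
\|\tu_i^0\nu_j^0\tu_i^{0*}-\nu_{j+1}^0\|^2
\leq S(\nu_0^0|\sigma)-S(\nu_b^0|\sigma)
\leq\log(D^2\Lambda^{2L+1})\leq c_\delta\log b.$$
Recall that $\tu_1^0=1$. It follows that for at least half of the $j<b$, we
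have $\|\tu_i^0\nu_j^0\tu_i^{0*}-\nu_j^0\|\leq c_\delta(b^{-1}\log b)^{1/2}$
for all $i$. By \eqref{disc}, the same estimate holds for $\tu_i$ and $\nu_j$.
The statement now follows from \eqref{PS}.
\end{proof}

The second property needs more notation. For Hilbert spaces $Y,Y'$ and
$v\in N\otimes B(Y',Y)$, we write $\widehat{v}=(\pi\otimes\id)(v)$.
We call a map $\cB\otimes B(Y)\to\cB\otimes B(Y')$ \textit{inner} if it has
the form $x\mapsto\sum_n\widehat{v}_n^*x\widehat{v}_n$ for a sequence with
$\sum_nv_n^*v_n=1$. Compositions of inner maps are inner, and inner maps from
$\cB$ to $\cB$ belong to $\cD$. We define
$\pi_j:N\to\cB\otimes B(L^2(G^j))$ by
$$\pi_j(x)(s,g_1,\dots,g_j)=\alpha_{sg_1\cdots g_j}(x).$$
Then $\pi_0=\pi$, $\pi_{j+1}=(\pi_j\otimes\id)\circ\pi$, and
$\pi_L(u_i)=(\pi\otimes\id)(\tu_i)$.

For $\eta\in L^2(N)\otimes Y$ and $e\in L^2(G)$, we define
$\eta\odot e\in L^2(M)\otimes L^2(G)\otimes Y$ by
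$(\eta\odot e)(s)=e(s)U_s\eta$. Then
\begin{equation}\label{odot}
\|\eta\odot e\|=\|\eta\|\|e\|,\qquad
\widehat{v}(\eta\odot e)=(v\eta)\odot e.
\end{equation}
Elements of $\cB\otimes B(X)$ act trivially on additional tensor factors
such as $\C^{I_k}$ and $\overline{X}$.

\begin{lemma}
There are inner maps $R_k:\cB\to\cB\otimes B(X)$, $k\in\Omega$, such that
for all $x\in\cB$ and $e\in L^2(G)$,
$$\sum_{k\in\Omega}\sum_{i=1}^m
\big\|[R_k(x),\pi_L(u_i)](\Psi_k\odot e)\big\|^2\leq4m^2\|x\|^2\|e\|^2.$$
\end{lemma}

\begin{proof}
For $0\leq j\leq L$, let $T_j$ be the inner map on $\cB\otimes B(L^2(G^j))$
given by the column $\pi_j(a^{(L-j)})$. For $j<L$, let
$E_j=\id\otimes\omega_f$ be the inner map from $\cB\otimes B(L^2(G^{j+1}))$
to $\cB\otimes B(L^2(G^j))$. Let $(w_i)$ be the family of Lemma 2.3, (1) used
in the definition of $a^{(L-j)}$, and put
$$W_j(x)=\sum_i(\pi_j\otimes\id)(w_i)\,x\,(\pi_j\otimes\id)(w_i)^*.$$
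This is an inner map in the direction opposite to $E_j$. Applying $\pi_j$ to
the identities of Lemma 2.3, (1), we obtain
$$T_j=E_j\circ T_{j+1}^b\circ W_j.$$

By repeated substitution, we write $T_0=\Theta_1\circ\cdots\circ\Theta_n$,
where each $\Theta_p$ is an $E_j$, a $W_j$, or $T_L$. The factor $T_L$ occurs
$b^L$ times. Its occurrences are labelled by $k\in\Omega$, so that the
composition of all factors on the left of the $k$th occurrence is
$$P_k=E_0\circ T_1^{k_1}\circ E_1\circ T_2^{k_2}\circ\cdots\circ
E_{L-1}\circ T_L^{k_L}.$$
Let $R_k$ be the composition of all factors on its right. By \eqref{odot} and
the definition of $\Psi_k$,
\begin{equation}\label{past}
\inpr{P_k(y)(\xi\odot e)}{\xi\odot e}
=\inpr{y(\Psi_k\odot e)}{\Psi_k\odot e},\qquad y\in\cB\otimes B(X).
\end{equation}

Put $x_p=\Theta_{p+1}\circ\cdots\circ\Theta_n(x)$. We have a telescoping sum
$$\sum_{p=1}^n\Theta_1\circ\cdots\circ\Theta_{p-1}
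\big(\Theta_p(x_p^*x_p)-\Theta_p(x_p)^*\Theta_p(x_p)\big)
=T_0(x^*x)-T_0(x)^*T_0(x)\leq\|x\|^2,$$
and every term is positive by the Schwarz inequality. Keeping only the terms
with $\Theta_p=T_L$, we get $\sum_kP_k(\Gamma(R_k(x)))\leq\|x\|^2$, where
$$\Gamma(y)=T_L(y^*y)-T_L(y)^*T_L(y)
=\frac1m\sum_i|\pi_L(u_i)^*y\pi_L(u_i)-T_L(y)|^2.$$
Since $u_1=1$, we have $\sum_i|[y,\pi_L(u_i)]|^2\leq4m^2\Gamma(y)$.
The statement follows from \eqref{past}.
\end{proof}

Now we combine the two properties.

\begin{proposition}
For every Lipschitz system, there is $\Theta\in\cD$ whose range commutes with
$\pi(u_1),\dots,\pi(u_m)$.
\end{proposition}

\begin{proof}
Let $\cF$ be a finite subset of the unit ball of $\cB$, and let $\cE$ be a
finite set of unit vectors of $L^2(G)$ lying in $C_c(G)$. From now on,
constants may depend on $\cF$ and $\cE$. We partition the union of the
supports of the members of $\cE$ into cells $S_1,\dots,S_D$ with base points
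$s_1,\dots,s_D$, where $D\leq cb^{2d}$.

We apply Lemma 3.4 to all $x\in\cF$ and all vectors $e1_{S_q}$ with
$e\in\cE$, and add the results. As $\sum_q\|e1_{S_q}\|^2=1$, the total is at
most $4m^2|\cF||\cE|$. Hence among the at least $b^L/2$ indices of Lemma 3.3
there is one, say $k$, with the following property. For each of the operators
$$Z=[R_k(x),\pi_L(u_i)],\qquad x\in\cF,\ 1\leq i\leq m,$$
and each $e\in\cE$, we have
$\sum_q\|Z(\Psi_k\odot e1_{S_q})\|^2\leq cb^{-L}$.
Since $L=2d+1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{cells}
\sum_q\|Z(\Psi_k\odot e1_{S_q})\|\leq(cDb^{-L})^{1/2}\leq cb^{-1/2}.
\end{equation}
We fix this $k$ and put
$\zeta=\nu_k^{1/2}\in L^2(N)\otimes X\otimes\overline{X}$.

First we pass from $\Psi_k$ to $\zeta$. Regarding $\Psi_k$ as a row indexed
by $I_k$, we have $\zeta=|\Psi_k^*|=\Psi_kv$ for a partial isometry
$v\in N\otimes B(X,\C^{I_k})$. For $s\in S_q$, Lemma 3.2, (3) and \eqref{PS}
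give
$$\|U_s\Psi_k-U_{s_q}\Psi_k\|\leq c_\delta/b,\qquad
\|U_s\zeta-U_{s_q}\zeta\|\leq c_\delta/b.$$
Put $v_q=(\alpha_{s_q}\otimes\id)(v)$. Then
$U_{s_q}\zeta=(U_{s_q}\Psi_k)v_q$, and so
$$\Big\|\zeta\odot e-\sum_q(\Psi_k\odot e1_{S_q})v_q\Big\|\leq c_\delta/b.$$
Right multiplication by $v_q$ is a contraction that does not depend on the
variable $s$, and therefore commutes with $Z$. As $\|Z\|\leq2$,
\eqref{cells} implies
\begin{equation}\label{small}
\|Z(\zeta\odot e)\|\leq c_\delta b^{-1/2},\qquad e\in\cE.
\end{equation}

Next we turn $\zeta$ into an inner map. The restriction $\psi$ of $\nu_k$ to
$N$ is $\int|F(g)|^2\varphi_{k,g}\,dg$. By Lemma 3.2, (1), it is faithful and
$\|\psi-\varphi\|\leq c\delta$. For $y\in N$ we have
$\|\zeta y\|^2=\psi(yy^*)=\|\psi^{1/2}y\|^2$. Thus there is an isometry
$\kappa\in N\otimes B(\C,X\otimes\overline{X})$ with
$\kappa\psi^{1/2}=\zeta$, and \eqref{PS} gives
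$\|\kappa\xi-\zeta\|\leq c\delta^{1/2}$. Moreover, Lemma 3.2, (1) and (ii)
give
$$\|\zeta\tu_i-\zeta u_i\|^2
\leq\Lambda^{2L}\sup_{|h|\leq L\delta}\|(\alpha_h(u_i^*)-u_i^*)\xi\|^2
\leq c\delta^2.$$
Since $\kappa u_i\xi=(\kappa\xi)u_i$, these estimates and Lemma 3.3 yield
\begin{equation}\label{kappa}
\|\kappa u_i\xi-\tu_i\zeta\|\leq\varepsilon,\qquad i=1,\dots,m,
\end{equation}
where $\varepsilon=c\delta^{1/2}+c_\delta(b^{-1}\log b)^{1/4}$.

We define $\Theta\in\cD$ by
$\Theta(x)=\widehat{\kappa}^*(R_k(x)\otimes1_{\overline{X}})\widehat{\kappa}$.
Let $x\in\cF$ and $e,e'\in\cE$, and let $y,y'\in M$ be contractions, acting on
$L^2(M)$ from the right. By \eqref{odot},
\begin{align*}
\inpr{[\Theta(x),\pi(u_i)](\xi\odot e)y}{(\xi\odot e')y'}
&=\inpr{R_k(x)(\kappa u_i\xi\odot e)y}{(\kappa\xi\odot e')y'}\\
&\quad-\inpr{R_k(x)(\kappa\xi\odot e)y}{(\kappa u_i^*\xi\odot e')y'}.
\end{align*}
We apply \eqref{kappa} to $1$, $u_i$ and $u_i^*$. It shows that the
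right-hand side is within $4\varepsilon$ of
$\inpr{Z(\zeta\odot e)y}{(\zeta\odot e')y'}$. By \eqref{small}, its absolute
value is thus at most $4\varepsilon+c_\delta b^{-1/2}$. This is as small as we
like if we choose first $\delta$ small and then $b$ large.

Finally, each $U_s\xi$ is the vector of a faithful state of $M$, and so it is
cyclic for the right action of $M$. Hence the vectors $(\xi\odot e)y$, with
$e\in C_c(G)$ and $y\in M$, are total in $L^2(M)\otimes L^2(G)$.
Let $\cF$ and $\cE$ increase and the error tend to $0$. Any cluster point of
the maps $\Theta$ in the compact set $\cD$ has the required property.
\end{proof}

\subsection{Passing to the core}
A state on a type III algebra may have a trivial centralizer, so that
Proposition 3.5 does not apply to it directly. The canonical extension removes
this difficulty.

Let $\tN=N\rtimes_{\sigma^\varphi}\R$ be the core, with implementing unitaries
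$\lambda^\varphi(t)$, dual action $\theta$, and trace $\tau$ satisfying
$\tau\circ\theta_s=e^{-s}\tau$. The canonical extension $\ta$ is the action of
$G$ on $\tN$ that extends $\alpha$ and satisfies
$$\ta_g(\lambda^\varphi(t))=[D(g\varphi):D\varphi]_t\lambda^\varphi(t).$$
It preserves $\tau$ and commutes with $\theta$; see \cite{HS} and
\cite[Sections 2 and 5]{I1}. The conditional expectation from $M$ onto $N$
gives an inclusion $\tN\subset\tM$ that is compatible with $\theta$ and has a
faithful normal conditional expectation.

\begin{theorem}[Averaging Theorem]
Let $N\subset M$ be an inclusion of von Neumann algebras with a faithful
normal conditional expectation, and let $\alpha$ be an action of a locally
compact group $G$ on $N$. Then
$$\pi_\alpha(N)\subset M\otimes B(L^2(G))$$
has the averaging property. In particular, if $\alpha$ extends to $M$, so
does the inclusion $N\subset M\rtimes_\alpha G$.
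\end{theorem}

\begin{proof}
First assume that $N$ has a faithful normal semifinite trace that is scaled by
$\alpha$ through a character. Let $\cU$ be the generating set of Lemma A.1.
For $u\in\cU$, the maps in $\cD$ whose range commutes with $\pi(u)$ form a
closed subset of $\cD$. By Proposition 3.5, these subsets have the finite
intersection property. A map in their intersection has its range in
$\pi(N)'\cap\cB$.

In the general case, let $N_1\subset M_1$ be the crossed products of
$\tN\subset\tM$ by $\theta$, realized in $\tM\otimes B(L^2(\R))$.
The group $G$ acts on $N_1$ by $\beta=\ta\otimes\id$, and
$$\pi_\beta\circ\pi_\theta:\tN\longrightarrow M_1\otimes B(L^2(G))
\subset\tM\otimes B(L^2(\R\times G))$$
is the embedding attached to the action $(s,g)\mapsto\theta_s\circ\ta_g$.
This action scales $\tau$, so the first part of the proof applies to it.
By restriction, we obtain
$$\Theta\in\cD\big(\pi_\beta(N_1)\subset M_1\otimes B(L^2(G))\big)$$
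whose range commutes with $\pi_\beta(\pi_\theta(\tN))$. The algebra $N_1$ is
generated by $\pi_\theta(\tN)$ and a one-parameter unitary group normalizing
it. Composing $\Theta$ with a cluster point of the Ces\`aro means of the
conjugations by this group, we see that
$\pi_\beta(N_1)\subset M_1\otimes B(L^2(G))$ has the averaging property.

We return to $N$ by Takesaki duality. After a Fourier transform, the function
$t\mapsto\lambda^\varphi(t)$ is a unitary $Y\in\tN\otimes B(L^2(\R))$ with
$(\theta_s\otimes\id)(Y)=(1\otimes l(s)^*)Y$. Hence $\Ad\,Y^*$ carries
$N_1\subset M_1$ onto $N\otimes B(L^2(\R))\subset M\otimes B(L^2(\R))$.
It carries $\beta_g$ to $\Ad\,v_g\circ(\alpha_g\otimes\id)$, where
$v_g=Y^*(\ta_g\otimes\id)(Y)$. As $v_g$ is fixed by $\theta\otimes\id$, the
function $g\mapsto v_g$ is a unitary in
$N\otimes B(L^2(\R))\otimes L^\infty(G)$. Conjugating by its adjoint, we find
that
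$$\pi(N)\otimes B(L^2(\R))\subset\cB\otimes B(L^2(\R))$$
has the averaging property. Let $\Theta'$ be a map witnessing this, and let
$\omega$ be a vector state of $B(L^2(\R))$. Then
$x\mapsto(\id\otimes\omega)(\Theta'(x\otimes1))$ belongs to $\cD$, and its
range commutes with $\pi(N)$.

The last assertion follows by restriction to $M\rtimes_\alpha G$.
\end{proof}

\section{Bicentralizers}
In this section, $\varphi$ is a faithful normal state on $M$,
$\xi=\varphi^{1/2}$, and $\gamma$ is a $\varphi$-preserving action of a group
$H$ on $M$. We assume that $\gamma$ \textit{contains the modular group}, in
the sense that $\sigma^\varphi_t=\gamma_{\iota(t)}$ for a continuous
homomorphism $\iota:\R\to H$. There are two main examples.
\begin{itemize}
\item[(a)] $\varphi$ is a trace and $\gamma$ is any trace preserving action.
Here $\iota$ is trivial.
\item[(b)] $\alpha$ is any $\varphi$-preserving action of $G$,
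$H=G\times\R$, and $\gamma_{(g,t)}=\alpha_g\circ\sigma^\varphi_t$.
Here $\ta$ fixes $\lambda^\varphi(t)$, and so
$M\rtimes_\gamma H=\tM\rtimes_{\ta}G$.
\end{itemize}
Let $N\subset M$ be a von Neumann subalgebra that is globally invariant under
$\gamma$. By Takesaki's theorem, it is the range of a $\varphi$-preserving
normal conditional expectation. We apply Section 2 to the restrictions of
$\varphi$ and $\gamma$ to $N$.

\begin{definition}
A bounded sequence $(v_n)$ in $N$ is \textit{asymptotically invariant} if
$$\|(\gamma_h(v_n)-v_n)\xi\|+\|(\gamma_h(v_n)-v_n)^*\xi\|\longrightarrow0$$
uniformly for $h$ in compact subsets of $H$. The \textit{bicentralizer}
$\Bic(N\subset M,\gamma)$ is the set of $x\in M$ such that $[x,v_n]\to0$
strongly for every such sequence. We write $\Bic(M,\gamma)$ when $N=M$.
\end{definition}

In case (a) this is the bicentralizer of \cite{HM}; nets may be replaced with
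sequences because $H$ is $\sigma$-compact. In case (b) with $G$ trivial it is
Connes' bicentralizer, or its relative version.

We first show that balanced columns may be used in place of single elements.

\begin{lemma}
Let $(a^n)$ be a sequence of balanced columns in $N$ such that
$\mu_h(a^n)\to0$ uniformly on compact subsets of $H$. Then
$$\sum_i(a_i^n)^*xa_i^n\longrightarrow x$$
strongly for every $x\in\Bic(N\subset M,\gamma)$.
\end{lemma}

\begin{proof}
We drop the index $n$. Since $a$ is balanced, $y\xi\mapsto ya\xi$ is an
isometry of left $N$-modules. Hence $a_i\xi=\xi b_i$ with $b_i\in N$ and
$\sum_ib_ib_i^*=1$. Let $q(t)=\pi^{-1/2}e^{-t^2}$, and put
$$a_i'=\int_\R q(t)\sigma_t^\varphi(a_i)\,dt
=\int_\R q(t+\tfrac{\sqrt{-1}}{2})\sigma_t^\varphi(b_i)\,dt.$$
The two integrals agree because $a_i\xi=\Delta_\varphi^{1/2}b_i\xi$.
They show that $\sum_ia_i'^*a_i'\leq1$ and $\sum_ia_i'a_i'^*\leq e^{1/2}$.
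As $\gamma$ contains the modular group, the spectral measure of
$\log\Delta_\varphi$ at $a\xi$ converges weakly to the point mass at $0$.
The functions $1-e^{-s^2/4}$ and $(1-e^{s/2})e^{-s^2/4}$ are bounded and
continuous, and vanish at $0$. Therefore
$$\|(a-a')\xi\|\longrightarrow0,\qquad\|a'\xi-\xi a'\|\longrightarrow0.$$
Let $z=(z_j)$ be the family of the real and imaginary parts of the $a_i'$.
Then $\sum_jz_j^2\leq2$, $\|z\xi-\xi z\|\to0$, and $\mu_h(z)\to0$ uniformly on
compact sets.

Let $A=\sum_j\epsilon_jz_j$, where the $\epsilon_j$ are independent random
signs. For every $\eta\in L^2(M)$,
\begin{equation}\label{fourth}
\E\|A^2\eta\|^2=\Big\|\sum_jz_j^2\eta\Big\|^2
+\sum_{i<j}\|(z_iz_j+z_jz_i)\eta\|^2\leq12\|\eta\|^2.
\end{equation}
We also have $\E\|A\xi-\xi A\|^2\to0$. The function
$\ell(h)=\|U_hA\xi-A\xi\|$ satisfies $\E\,\ell(h)^2=\mu_h(z)^2$ and
$\ell(h)\leq\ell(hh')+\ell(h')$. We integrate the last inequality over $h'$ in
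a compact neighborhood of the identity. This bounds the supremum of $\ell$ on
a compact set by a multiple of its integral over a larger compact set, so the
supremum tends to $0$ in probability.

Fix $t>0$ and put $v=\exp(\sqrt{-1}\,tA)$. For self-adjoint $A',A\in N$,
differentiation in $t$ gives
$$\|\exp(\sqrt{-1}\,tA')\xi-\xi\exp(\sqrt{-1}\,tA)\|\leq t\|A'\xi-\xi A\|.$$
Taking $A'=\gamma_h(A)$ and $A'=A$, we get
$$\|(\gamma_h(v)-v)\xi\|\leq t\,\ell(h)+2t\|A\xi-\xi A\|,$$
and the same bound holds for $v^*$. It follows that $\|[x,v]\xi\|\to0$ in
probability. Otherwise we could choose values of the signs along a
subsequence and obtain an asymptotically invariant sequence that does not
asymptotically commute with $x$. By boundedness, $\E\|[x,v]\xi\|^2\to0$.

Now $\|(v-1-\sqrt{-1}\,tA)\eta\|\leq t^2\|A^2\eta\|/2$. Applying this and
\eqref{fourth} to $\eta=\xi$ and $\eta=x\xi$, we obtain
$$\limsup_n\Big(\sum_j\|[x,z_j]\xi\|^2\Big)^{1/2}
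=\limsup_n\big(\E\|[x,A]\xi\|^2\big)^{1/2}\leq\sqrt{12}\,t\|x\|.$$
Since $t$ is arbitrary, $\sum_i\|[x,a_i']\xi\|^2\to0$. The operators $a-a'$
are uniformly bounded, commute with the right action of $M$, and tend to $0$
on $\xi$. Hence they tend to $0$ on every vector, and so
$\sum_i\|[x,a_i]\xi\|^2\to0$. Finally,
$(\sum_ia_i^*xa_i-x)\xi=\sum_ia_i^*[x,a_i]\xi\to0$.
\end{proof}

For $y\in M\otimes B(L^2(H))$, we call the elements
$(\id\otimes\omega)(y)\in M$, $\omega\in B(L^2(H))_*$, the
\textit{Fourier coefficients} of $y$. When $H$ is discrete and $y$ is in the
crossed product, they have the same closed span as the translates of the
usual Fourier coefficients.

\begin{theorem}
Let $N\subset M$, $\varphi$ and $\gamma$ be as above, and assume that $H$ is
amenable. Then $\Bic(N\subset M,\gamma)$ is the weak$*$ closed linear span of
the Fourier coefficients of the elements of
$$N'\cap(M\rtimes_\gamma H).$$
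\end{theorem}

\begin{proof}
Put $\cB=M\otimes B(L^2(H))$ and $Q=\pi_\gamma(N)'\cap\cB$. Let $S$ be the
weak$*$ closed span of the Fourier coefficients of the elements of $Q$.
The algebra $Q$ is invariant under $\gamma\otimes\Ad\,l$, and its fixed point
algebra is $Q^H=N'\cap(M\rtimes_\gamma H)$. It contains the equivariant copy
$1\otimes L^\infty(H)$ of $L^\infty(H)$. By the Landstad type theorem
\cite[Chapter II, Section 2]{NT}, $Q$ is therefore the crossed product of
$Q^H$ by a coaction of $H$, so that $Q^H(1\otimes L^\infty(H))$ spans a weak$*$
dense subspace of $Q$. Hence $S$ is the space in the statement.

Let $y\in Q$ and let $(v_n)$ be asymptotically invariant. Then
$v_n\otimes1-\pi_\gamma(v_n)$ tends to $0$ strongly, and so does
$$[(\id\otimes\omega)(y),v_n]
=(\id\otimes\omega)\big([y,v_n\otimes1-\pi_\gamma(v_n)]\big).$$
Since $\|[x,v_n]\xi\|\leq\|v_n\|\|x\xi\|+\|x\|\|v_n\xi-\xi v_n\|
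+\|x\xi\|\|v_n\|$ and $\|v_n\xi-\xi v_n\|\to0$ (the spectral measures of
$\log\Delta_\varphi$ at $v_n\xi$ and $v_n^*\xi$ concentrate at $0$), the
bicentralizer is a strongly closed subspace of $M$.
Thus $S\subset\Bic(N\subset M,\gamma)$.

Conversely, let $x\in\Bic(N\subset M,\gamma)$, and let $\psi\in M_*$ vanish on
$S$. It suffices to show that $\psi(x)=0$. By amenability, there are unit
vectors $f_n\in L^2(H)$ such that $\|l(h)f_n-f_n\|\to0$ uniformly on compact
sets. For a column $a$ in $N$, let $T_a$ be the map on $\cB$ given by
$\pi_\gamma(a)$. The functional $\psi\otimes\omega_{f_n}$ vanishes on $Q$.
By Theorem 3.6, $0$ lies in the weak closure in $\cB_*$ of the convex set of
all $(\psi\otimes\omega_{f_n})\circ T_a$, and hence in its norm closure.
We choose a column $a$ with
$$\|(\psi\otimes\omega_{f_n})\circ T_a\|\leq1/n.$$
Let $a^n=a^\sharp$ and $(w_i)$ be given by Lemma 2.3 for $a$ and $f_n$.
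The element $x_n=\sum_iw_ixw_i^*$ of $\cB$ has norm at most $\|x\|$, and
Lemma 2.3, (1) gives
$$\sum_{i,j}(a^n_{ij})^*xa^n_{ij}=(\id\otimes\omega_{f_n})(T_a(x_n)).$$
The value of $\psi$ on this element has modulus at most $\|x\|/n$.
On the other hand, $a^n$ is balanced, and
$\mu_h(a^n)\leq3\|l(h)f_n-f_n\|$ because $U_h\xi=\xi$. By Lemma 4.2, the
left-hand side converges to $x$. Therefore $\psi(x)=0$.
\end{proof}

The conjecture of Houdayer and Marrakchi is the tracial case of the next
statement.

\begin{corollary}
For $\gamma$ as above with $H$ amenable, the following are equivalent:
\begin{itemize}
\item[$(1)$] $M'\cap(M\rtimes_\gamma H)=\C$.
\item[$(2)$] $\gamma$ is faithful and $\Bic(M,\gamma)=\C$.
\end{itemize}
In particular, they are equivalent for every action of an amenable locally
compact group on a $\mathrm{II}_1$ factor.
\end{corollary}

\begin{proof}
(1) $\Rightarrow$ (2). Theorem 4.3 gives $\Bic(M,\gamma)=\C$. If
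$\gamma_h=\id$, the unitary implementing $\gamma_h$ in the crossed product
commutes with $M$, so $h$ is the identity.

(2) $\Rightarrow$ (1). Let $y\in M'\cap(M\rtimes_\gamma H)$. Its Fourier
coefficients are scalars, so $y=1\otimes z$. The operator $z$ commutes with
the functions $s\mapsto\psi(\gamma_s(x))$, where $\psi\in M_*$ and $x\in M$.
These separate the points of $H$, and so they generate $L^\infty(H)$.
Thus $z\in L^\infty(H)$. As $z$ commutes with $l(H)$, it is a scalar.
\end{proof}

In case (b), Theorem 4.3 says that an action can enlarge the bicentralizer of
a state only through the failure of freeness of its canonical extension.

\begin{corollary}
Let $\alpha$ be a $\varphi$-preserving action of an amenable group $G$ on $M$
such that $M'\cap(\tM\rtimes_{\ta}G)\subset\tM$. Then
$$\Bic(M,\alpha\times\sigma^\varphi)=\Bic(M,\sigma^\varphi).$$
If $M$ is a type $\mathrm{III}_1$ factor, both are $\C$.
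\end{corollary}

\begin{proof}
The relative commutant is $\pi_{\ta}(M'\cap\tM)$. Since $M'\cap\tM$ is
invariant under $\ta$, its Fourier coefficients have the same closed span as
those of $M'\cap\tM$. So the equality follows from Theorem 4.3, applied to
$G\times\R$ and to $\R$. By the Connes--Takesaki relative commutant theorem
\cite{CT}, $M'\cap\tM$ is the center of $\tM$, which is trivial in the type
$\mathrm{III}_1$ case.
\end{proof}

Our last application is an analogue of the Connes--St{\o}rmer transitivity
theorem.

\begin{corollary}
Let $\alpha$ be a strictly outer action of an amenable group $G$ on a
$\mathrm{II}_1$ factor $M$, and let $(v_g)$ be a unitary $\alpha$-cocycle.
Then there are unitaries $w_n\in M$ such that
$\|v_g-w_n\alpha_g(w_n)^*\|_2\to0$ uniformly on compact sets.
\end{corollary}

\begin{proof}
The action $\beta_g=\Ad(1\oplus v_g)\circ(\alpha_g\otimes\id)$ on
$P=M\otimes M_2(\C)$ is strictly outer, so $\Bic(P,\beta)=\C$.
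Let $p=1\oplus0$. For a compact set $K\subset G$ and $\varepsilon>0$, let
$\mathcal{C}(K,\varepsilon)$ be the weakly closed convex hull of the elements
$upu^*$, where $u\in P$ is a unitary with
$\|\beta_g(u)-u\|_2\leq\varepsilon$ on $K$. Let $y$ be the element of minimal
$2$-norm in the intersection $\mathcal{C}$ of these sets. If $(u_n)$ is an
asymptotically invariant sequence of unitaries, every weak cluster point of
$u_nyu_n^*$ lies in $\mathcal{C}$ and has norm at most $\|y\|_2$.
Hence it equals $y$, and $\|u_nyu_n^*-y\|_2\to0$. The asymptotically invariant
sequences form a unital $C^*$-algebra, which is spanned by its unitaries.
Thus $y\in\Bic(P,\beta)$, and $y=1/2$.

Let $\mathcal{A}$ be the von Neumann subalgebra of a tracial ultrapower of $P$
formed by the sequences that are asymptotically invariant along the
ultrafilter. As $1/2\in\mathcal{C}$, for each $r$, $K$ and $\varepsilon$ there
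are $r$ unitaries $u$ as above such that the mean of the $upu^*$ is within
$2r^{-1/2}$ of $1/2$ in $2$-norm. Indeed, one can sample them independently
from a convex combination close to $1/2$. Hence $1/2$ lies in the closed convex
hull of the unitary orbit of $p$ in $\mathcal{A}$, and so it is the center
valued trace of $p$. Therefore $p$ and $1-p$ are equivalent in $\mathcal{A}$.
A partial isometry between them is represented by a sequence
$(w_n\otimes e_{21})$ with unitaries $w_n\in M$. Its asymptotic invariance
means that $\|v_g\alpha_g(w_n)-w_n\|_2\to0$ along the ultrafilter, uniformly on
compact sets. A subsequence has the required property.
\end{proof}

\begin{remark}
Theorem 3.6 holds for all groups, but amenability cannot be dropped from
Theorem 4.3. A Bernoulli action of a non-amenable discrete group on the
hyperfinite II$_1$ factor is outer and has only trivial asymptotically
invariant sequences, so its bicentralizer is the whole factor.
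For $H=\R$ and $\gamma=\sigma^\varphi$, our argument is another proof of
theorems of \cite{HM}, \cite{O} and \cite{Z}, and we claim no novelty for
that case.
\end{remark}

\appendix
\section{Existence of Lipschitz systems}
Here we supply the smoothing argument used in Theorem 3.6. It relies on the
Gleason--Yamabe theorem \cite[Chapter IV]{MZ} in the following form: $G$ has an
open subgroup $G_0$ with a decreasing sequence of compact normal subgroups
$C_n$, $n\geq1$, such that $\bigcap_nC_n$ is trivial and each $G_0/C_n$ is a
Lie group.

\begin{lemma}
Let $\alpha$ be an action of $G$ on $N$, and let $\tau$ be a faithful normal
semifinite trace with $\tau\circ\alpha_g=\chi(g)\tau$ for a continuous
character $\chi:G\to(0,\infty)$. Then there is a set $\cU$ of unitaries
generating $N$, each finite subset of which is contained in the set of
unitaries of a Lipschitz system.
\end{lemma}

\begin{proof}
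Let $G_n$ be the inverse image of the identity component of $G_0/C_n$, and let
$|\cdot|_n$ be a length on $G_n$ as in Definition 3.1. The groups $G_n$ are
open and decreasing, and for $n'\geq n$ the length $|\cdot|_n$ is bounded on
$G_{n'}$ by a multiple of $|\cdot|_{n'}$. We call $y\in N$
\textit{Lipschitz} in a given norm if $\|\alpha_g(y)-y\|=O(|g|_n)$ for some
$n$, on subsets of $G_n$ where $|\cdot|_n$ is bounded. The same then holds for
all larger $n$. Averaging against smooth compactly supported functions on the
groups $G_n/C_n$ shows that the self-adjoint elements that are Lipschitz in
the operator norm span a weakly dense subspace of $N$.

Take a nonsingular positive $\rho_0\in N$ with $\tau(\rho_0)<\infty$, and put
$$\rho=\int_{G_1}e^{-\lambda|g|_1}\alpha_g(\rho_0)\,dg.$$
Both $\chi$ and the volume of balls in $G_1/C_1$ grow at most exponentially.
So for large $\lambda$, $\rho$ is a nonsingular positive element of $N$ with
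finite trace. For $g\in G_1$ we have
\begin{equation}\label{rho}
e^{-\lambda|g|_1}\rho\leq\alpha_g(\rho)\leq e^{\lambda|g|_1}\rho.
\end{equation}
Let $r=\rho^{1/2}$. By operator monotonicity of the square root,
$\pm(\alpha_g(r)-r)\leq(e^{\lambda|g|_1/2}-1)r$, and so $r$ is Lipschitz in
$\|\cdot\|_2$. Recall that a Lipschitz function vanishing at $0$ acts on the
self-adjoint part of $L^2(N,\tau)$ as a Lipschitz map. Hence for $t>0$, the
elements $\min(r,t)$ and $(r-t)_+$ are Lipschitz in $\|\cdot\|_2$.

Let $\cU$ be the set of unitaries
$$u=\exp\big(\sqrt{-1}\,(r-t)_+\,y\,(r-t)_+\big),$$
where $t>0$ and $y$ is self-adjoint and Lipschitz in the operator norm.
Each $u-1$ is Lipschitz in $\|\cdot\|_2$. The set $\cU$ is self-adjoint and
contains $1$. The von Neumann algebra it generates contains all $ryr$, and so
it is $N$.

Given a finite subset of $\cU$, we enlarge it so that it is self-adjoint and
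contains $1$. Let $t$ be the least of the parameters occurring in it.
Let $\xi$ be the unit vector proportional to $\min(r,t)$, and put
$\varphi=\tau(\xi^2\,\cdot)$. The given unitaries commute with $\xi$, because
$\xi$ is a scalar on the spectral projection of $r$ for $(t,\infty)$.
We use $G_n$, $C_n$ and $|\cdot|_n$ with $n$ sufficiently large.
Condition (i) of Definition 3.1 follows from \eqref{rho}, since $\xi^2$ lies
between two positive multiples of $\rho$. Condition (ii) for $|g|_n\leq1$
follows from the above, since $\xi$ is a bounded operator and
$U_g\xi=\chi(g)^{-1/2}\alpha_g(\xi)$. For $|g|_n\geq1$ it holds as soon as
$\Lambda\geq2$.
\end{proof}

\end{document}
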